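\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Asymptotic stability of Degasperis-Procesi solitary waves]{Asymptotic stability in $L^2$ of smooth solitary waves for the Degasperis-Procesi Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Degasperis-Procesi equation is a shallow-water model which supports both smooth solitons and shock waves. We prove that every smooth soliton is orbitally and asymptotically stable under arbitrary small $L^2$ perturbations. No smoothness, boundedness or sign condition is imposed on the data. The result holds for the unique global entropy solution, and thus beyond wave breaking. The convergence is exponentially fast in a weighted norm if the data decay exponentially on the right. Ordered, well-separated trains of solitons are orbitally and asymptotically stable as well. The proof rests on an explicit virial identity with a sign at every wave speed, and on a Lyapunov functional which shocks can only decrease.
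\end{abstract}

\maketitle

\section{Introduction}

The Degasperis-Procesi (DP) equation
\begin{equation}\label{DPm}
m_t+2ku_x+3mu_x+um_x=0,\qquad m\triangleq u-u_{xx},\qquad x\in\R,\ t>0,
\end{equation}
was singled out in \cite{DP} by an integrability test which is also passed by the Korteweg-de Vries (KdV) and Camassa-Holm (CH) equations. Like the CH equation, it describes shallow-water waves of moderate amplitude \cite{CL}. Unlike the CH equation, it is a Burgers equation with a source that involves no derivative of $u$:
\begin{equation}\label{DP}
u_t+\big(\tfrac12u^2\big)_x+P_x=0,\qquad P=P[u]\triangleq(1-\partial_x^2)^{-1}\big(\tfrac32u^2+2ku\big).
\end{equation}
Smooth solutions may break in finite time \cite{LY}, and weak solutions may contain shocks \cite{CK1}.

The nature of the solitary waves depends on $k$. For $k=0$ they are peakons, which are orbitally \cite{LL} and asymptotically \cite{Mo} stable among solutions with $m\ge0$.

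For $k>0$, which we assume from now on, Li, Liu and Wu \cite{LLW1} constructed a smooth even solitary wave $\phi_c(x-ct)$ for each $c>2k$ and proved its spectral stability. They later proved orbital stability of one soliton \cite{LLW2} and of soliton trains \cite{LLW3}, for data in $H^s$, $s>3/2$, with
\begin{equation}\label{sign}
u_0-u_0''+\tfrac23k>0 .
\end{equation}
This condition excludes wave breaking. It also underlies the orbital stability results in stronger norms \cite{LP,LoL}, and the inverse scattering analysis of smooth decaying solutions \cite{ZWF}. Recently Deng, Johnson and Lafortune \cite{DJL} proved \emph{linear} asymptotic stability in exponentially weighted spaces. They left the nonlinear problem open, because the iteration of Pego and Weinstein \cite{PW} loses a derivative. For the CH equation, asymptotic stability of smooth solitons was obtained in \cite{CLLW} by a rigidity argument that uses complete integrability. Here we prove nonlinear asymptotic stability for the DP equation, on a full $L^2$ neighborhood of the soliton.

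We first specify the class of solutions. An \emph{entropy solution} on $[0,T)$ is a function $u$ such that
\begin{itemize}
\item $u\in C([0,T);L^2(\R))\cap L^\infty_{loc}((0,T);L^\infty(\R))$;
\item $\eta(u)_t+q(u)_x+\eta'(u)P_x\le0$ in $\mathcal D'((0,T)\times\R)$ for every convex $\eta\in C^2(\R)$, where $q'(u)=u\eta'(u)$.
\end{itemize}
The choices $\eta=\pm u$ give \eqref{DP}. Strong solutions are entropy solutions while they exist.

\begin{theorem}[existence]\label{existence}
Every $u_0\in L^2(\R)$ generates an entropy solution on $[0,\infty)$, which is unique on every interval $[0,T)$. For $t>0$ it satisfies
\begin{equation}\label{apriori}
\|u(t)\|_{L^2}\le2\|u_0\|_{L^2},\qquad \|u(t)\|_{L^\infty}\le C(1+t^{-1/3}),\qquad u_x(t)\le C(1+t^{-1}),
\end{equation}
where $C$ depends only on $k$ and on an upper bound for $\|u_0\|_{L^2}$.
\end{theorem}

For $k=0$, entropy solutions in $L^1\cap BV$ and their one-sided slope bound are due to Coclite and Karlsen \cite{CK1,CK2}. Smoothing effects like \eqref{apriori} are known for the Burgers-Hilbert and Burgers-Poisson equations \cite{BN,GN}.

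We turn to stability. With the notation
\[
G\triangleq(1-\partial_x^2)^{-1},\qquad K\triangleq(4-\partial_x^2)^{-1},\qquad M\triangleq1-3K,\qquad J\triangleq\partial_x(1+3G),
\]
equation \eqref{DP} reads $u_t=JH'(u)$, and strong solutions conserve
\[
H(u)=-\int\big(\tfrac16u^3+kuKu\big)\,dx,\qquad S(u)=\frac12\int uMu\,dx.
\]
The soliton is a critical point of $H+cS$, with Hessian $L_c=cM-2kK-\phi_c$. Three obstacles separate the known spectral properties of $L_c$ from asymptotic stability in $L^2$.
\begin{itemize}
\item The $L^2$ norm does not control $\int u^3$. As in \cite{KM,LLW2}, we interpolate with a one-sided bound on $u_x$. There the bound comes from a sign condition on the momentum. Here it comes from \eqref{apriori}, which holds for all data.
\item Shocks destroy the conservation of $H$ and $S$. However, the local part $\frac c2u^2-\frac16u^3$ of $H+cS$ is convex for $u<c$, and $\phi_c<c-2k$. Near the soliton it is therefore an entropy.
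\item The linearized flow gains no derivatives, so we look for decay by a virial argument. We show that along $v_t=JL_cv$ the quantity
\begin{equation}\label{virial}
\int\frac{-\phi_c'}{\phi_c\,(\phi_c+\frac43k)}\,(L_cv)^2\,dx
\end{equation}
is nonincreasing, for every $c>2k$.
\end{itemize}
The group velocities of \eqref{DP} linearized at zero fill the interval $[-k/4,2k]$. We accordingly measure convergence on
\[
\Omega_\theta(t)\triangleq\R\setminus\big[-(\tfrac k4+\theta)t,\ (2k+\theta)t\big],\qquad\theta>0 .
\]
Our main result is the following.

\begin{theorem}[asymptotic stability]\label{stability}
Let $c^0>2k$ and $0<\theta<c^0-2k$. There are $\e_0,\alpha_*,\lambda,C>0$ with the following property. Let $u$ be the entropy solution with datum $u_0$, where $\e\triangleq\|u_0-\phi_{c^0}\|_{L^2}\le\e_0$. Then there are a speed $c^+$ with $|c^+-c^0|\le C\e$ and a function $X\in C([0,\infty))\cap C^1((0,\infty))$ such that:
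\begin{enumerate}
\item The difference $u(t)-\phi_{c^0}(\cdot-X(t))$ is bounded by $C\e$ in $L^2$ for $t\ge0$, and by $C\e^{2/3}$ in $L^\infty$ for $t\ge1$.
\item As $t\to\infty$, we have $\dot X(t)\to c^+$ and
\[
\|u(t)-\phi_{c^+}(\cdot-X(t))\|_{(L^2\cap L^\infty)(\Omega_\theta(t))}\to0 .
\]
\item If in addition $e^{\alpha x}u_0\in L^2$ for some $0<\alpha\le\alpha_*$, then there is $X^+\in\R$ such that
\[
\big\|e^{\alpha\xi}\big(u(t,\xi+c^+t+X^+)-\phi_{c^+}(\xi)\big)\big\|_{L^2(d\xi)}=O(e^{-\lambda\alpha t})\quad\text{as }t\to\infty.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[soliton trains]\label{trains}
Let $2k<c_1^0<\dots<c_N^0$ and $0<\theta<c_1^0-2k$. There are $\e_0,\lambda,C>0$ with the following property. Suppose that $X_{j+1}^0-X_j^0\ge D$ for $j<N$ and
\[
\e\triangleq\Big\|u_0-\sum_j\phi_{c_j^0}(\cdot-X_j^0)\Big\|_{L^2}+e^{-\lambda D}\le\e_0 .
\]
Then there are speeds $c_j^+$ and functions $X_j$, with $|c_j^+-c_j^0|\le C\e$ and $\dot X_j(t)\to c_j^+$, such that $u(t)-\sum_j\phi_{c_j^0}(\cdot-X_j(t))$ obeys the bounds of Theorem \ref{stability}(1), and
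\[
\Big\|u(t)-\sum_j\phi_{c_j^+}(\cdot-X_j(t))\Big\|_{(L^2\cap L^\infty)(\Omega_\theta(t))}\to0\quad\text{as }t\to\infty .
\]
\end{theorem}

\begin{re}
Weak solutions cannot be avoided. Along the characteristics of a smooth solution, $\frac{d}{dt}u_x\le-u_x^2+\frac32(u+\frac23k)^2$, so a small but steep perturbation of $\phi_c$ breaks. Also, one cannot take $\theta=0$: apply Theorem \ref{trains} with a second, very small soliton far to the left. Statement (3) needs no smallness in the weighted norm. Our $\alpha_*$ is small, however, whereas the linear result of \cite{DJL} allows all $0<\alpha<\sqrt{1-2k/c^0}$.
\end{re}

\begin{re}
Several ideas come from the theory of generalized KdV equations. Virial identities for the dual variable $Lv$, with weight $-\phi'/\phi$, are due to Martel \cite{Ma}; see \cite{MM} for their direct nonlinear use. Sums of a weighted energy and a virial term appear in \cite{MMR}. The position-dependent speed used for trains is from \cite{MMT}. The use of convexity follows the relative entropy method \cite{Da}. The new ingredients are the weight in \eqref{virial}, the sign of the resulting fourth-order form, and its combination with the entropy inequalities. Complete integrability is not used.
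\end{re}

Section \ref{s:2} treats entropy solutions and proves Theorem \ref{existence}. Section \ref{s:3} contains the virial identity and a weighted energy-virial inequality. Theorems \ref{stability} and \ref{trains} are proved in Section \ref{s:4}. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\R)$, and $\kappa\triangleq\frac23k$. We often use
\[
JM=\partial_x,\qquad JK=\partial_xG,\qquad GM=K,\qquad \tfrac14\le M\le1 .
\]

\section{Degasperis-Procesi Entropy Solutions}\label{s:2}

We begin with a chain rule which allows us to compute as if $u$ were smooth. On a time interval $I=[t_1,t_2]$, consider
\begin{equation}\label{class}
\cF(t,u)=\alpha_0(t)+\int\Big(\alpha_1u+\tfrac12\alpha_2u^2-\tfrac16\alpha_3u^3+\alpha_4uKu+\alpha_5(Ku)^2\Big)dx,
\end{equation}
where $\alpha_0\in C^1(I)$, $\alpha_1\in C^1(I;H^1)$ and $\alpha_2,\dots,\alpha_5\in C^1(I;C^1_b(\R))$. For $u\in H^1$ define the \emph{formal derivative}
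\[
\dot\cF(t,u)\triangleq\partial_t\cF+(\partial_u\cF,JH'(u)).
\]
Integration by parts removes every derivative from $u$. This extends $\dot\cF$ to $L^2\cap L^\infty$, continuously along sequences which converge in $L^2$ and are bounded in $L^\infty$.

\begin{lemma}\label{chain}
Let $u$ be an entropy solution on $[0,T)$ and let $I\subset(0,T)$. Assume that $\alpha_3$ is either identically zero or everywhere positive, and that $\alpha_3u\le\alpha_2$ a.e. Then
\[
\cF(t_2,u(t_2))\le\cF(t_1,u(t_1))+\int_{t_1}^{t_2}\dot\cF(t,u(t))\,dt .
\]
\end{lemma}

\begin{proof}
By \eqref{DP}, $u\in C^1(I;H^{-1})$ and $Ku\in C^1(I;H^1)$. Hence the terms with $\alpha_0,\alpha_1,\alpha_4,\alpha_5$ obey the ordinary chain rule. Put
\[
-\nu_2\triangleq(\tfrac12u^2)_t+(\tfrac13u^3)_x+uP_x,\qquad-\nu_3\triangleq(\tfrac16u^3)_t+(\tfrac18u^4)_x+\tfrac12u^2P_x .
\]
Then $\nu_2\ge0$. On any open set where $u\le r$ for a constant $r$, the entropy with $\eta''=(r-u)_+$ gives $r\nu_2-\nu_3\ge0$. In particular $\nu_2$ and $\nu_3$ are measures.

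Suppose $\alpha_3>0$, and let $\delta>0$. Every point has a neighborhood on which $u\le\alpha_2/\alpha_3\le r\le\alpha_2/\alpha_3+\delta$ for some constant $r$. Thus $(\alpha_2/\alpha_3+\delta)\nu_2-\nu_3\ge0$, and letting $\delta\to0$ we obtain $\alpha_2\nu_2-\alpha_3\nu_3\ge0$. This inequality is obvious if $\alpha_3\equiv0$. Testing it against cutoffs which increase to the indicator of $(t_1,t_2)\times\R$ proves the lemma.
\end{proof}

Next, let $f\in L^2$ satisfy $f'\le B$ with $B>0$. On one side of a Lebesgue point $x_0$ we have $|f(x)|\ge|f(x_0)|-B|x-x_0|$. Therefore
\begin{equation}\label{interp}
|f(x_0)|^3\le3B\int_{|x-x_0|\le|f(x_0)|/B}f^2\,dx\le3B\|f\|^2 .
\end{equation}

We also use the classical theory of $u_t+(u^2/2)_x=f(t,x)$, where the given source $f$ is bounded, continuous and uniformly Lipschitz in $x$; see \cite{Kr,Da}. Bounded data generate a unique bounded entropy solution, which is continuous in time with values in $L^1_{loc}$. Write $\|u\|_*\triangleq\int e^{-|x|/2}|u|\,dx$. For $s<t$,
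\begin{gather}
\|u(t)\|_{L^p}\le\|u(s)\|_{L^p}+\int_s^t\|f\|_{L^p},\qquad p=2,\infty,\label{B1}\\
u_x(t)\le(t-s)^{-1}+B\qquad\text{if $B\ge0$ and $f_x\le B^2$ on }[s,t]\times\R,\label{B2}\\
\|(u-\tilde u)(t)\|_*\le\|(u-\tilde u)(s)\|_*+\int_s^t\Big((\|u\|_\infty+\|\tilde u\|_\infty)\|u-\tilde u\|_*+\|f-\tilde f\|_*\Big).\label{B3}
\end{gather}
The first two estimates follow from the energy estimate and the maximum principle for viscous approximations with mollified source. The third is Kruzhkov's inequality for two solutions, tested against $e^{-|x|/2}$.

\begin{proof}[Proof of Theorem \ref{existence}]
\textbf{Step 1. A priori bounds.} Let $u$ be any entropy solution. Since $\dot S=0$, Lemma \ref{chain} shows that $S(u(t))$ is nonincreasing. Hence $\|u(t)\|\le2\|u_0\|$. The source $f=-P_x$ satisfies
\[
f_x=\tfrac32(u+\kappa)^2-\tfrac32G\big((u+\kappa)^2\big)\le\tfrac32(u+\kappa)^2 ,
\]
so \eqref{B2} gives
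\begin{equation}\label{ole}
u_x(t)\le(t-s)^{-1}+2\kappa+2\sup_{[s,t]}\|u\|_\infty,\qquad0<s<t.
\end{equation}
Fix $0<t_0<t_1\le t_0+1$, and let $U\triangleq\sup_{t_0<t\le t_1}(t-t_0)^{1/3}\|u(t)\|_\infty$, which is finite. Using \eqref{interp} and \eqref{ole} with $s=(t_0+t)/2$, we find
\[
U^3\le12\|u_0\|^2(2+2\kappa+3U).
\]
Thus $U\le C$. The choice $t_0=\max\{t_1/2,t_1-1\}$ gives the $L^\infty$ bound in \eqref{apriori}. The slope bound then follows from \eqref{ole}.

\textbf{Step 2. Uniqueness.} The kernel of $\partial_xG$ is bounded by $e^{-|x|}$, so
\begin{equation}\label{Plip}
\|P[u]_x-P[\tilde u]_x\|_*\le C(1+\|u\|_\infty+\|\tilde u\|_\infty)\|u-\tilde u\|_* .
\end{equation}
Since $t^{-1/3}$ is integrable at $0$, \eqref{B3} and Gronwall's inequality give
\begin{equation}\label{lip}
\|u(t)-\tilde u(t)\|_*\le Ce^{Ct}\|u_0-\tilde u_0\|_* .
\end{equation}

\textbf{Step 3. Existence.} First let $u_0\in L^2\cap L^\infty$. Consider the $\|\cdot\|_*$-continuous curves $w$ on $[0,T]$ with $\|w(t)\|+\|w(t)\|_\infty\le r\triangleq\|u_0\|+\|u_0\|_\infty+1$. Map $w$ to the Burgers solution with datum $u_0$ and source $-P[w]_x$. By \eqref{B1}, \eqref{B3} and \eqref{Plip}, this is a contraction of a complete metric space if $T=T(r)$ is small. For the fixed point $u$, the entropy inequality with $\eta=u^2$ gives
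\[
\sup_{t\le T}\int_{|x|>2n}u^2\le\int_{|x|>n}u_0^2+\frac Cn+2\int_0^T\!\!\int_{|x|>n}|uP_x|\longrightarrow0\quad(n\to\infty).
\]
Hence $u\in C([0,T];L^2)$, and Step 1 allows us to continue $u$ globally.

For $u_0\in L^2$, take bounded data $u_0^n\to u_0$ in $L^2$. By \eqref{apriori} and \eqref{lip}, the solutions converge in $\|\cdot\|_*$, locally uniformly in time. The limit $u$ satisfies \eqref{apriori} and the entropy inequalities. It is $L^2$-continuous for $t>0$ by the tail estimate above. At $t=0$ it is weakly continuous, and $S(u(t))\le S(u_0)$. Since $\sqrt S$ is an equivalent Hilbert norm, it is strongly continuous there too.
\end{proof}

\section{Virial Analysis}\label{s:3}

In this section $\phi=\phi_c(\xi)$, $L=L_c$, and
\[
b\triangleq c+\kappa,\qquad h\triangleq c-\phi,\qquad w\triangleq K\phi,\qquad\text{so that}\qquad L=h-3bK .
\]
We take the following facts from \cite[Section 2, Theorem 3.1, and the proof of Lemma 4.2]{LLW1}.
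\begin{itemize}
\item The profile $\phi$ is even and positive, $h>2k=3\kappa$, and
\begin{equation}\label{profile}
6bw=\phi(c+h),\qquad h^2\phi'^2=\phi^2\Pi,\qquad\Pi\triangleq h^2-2\kappa h-\kappa c .
\end{equation}
\item The operator $L$ has one simple negative eigenvalue, and its kernel is spanned by $\phi'$. The rest of its spectrum is positive and bounded away from zero.
\item $L\partial_c\phi=-M\phi$ and $(\partial_c\phi,M\phi)=\frac{d}{dc}S(\phi_c)>0$.
\end{itemize}
By the standard argument of \cite[Theorem 3.3]{GSS}, the last two facts imply that $L$ is coercive on $Y_c\triangleq\{M\phi,\phi'\}^\perp$. Equivalently, there is $\lambda_0>0$ such that
\begin{equation}\label{coer}
(Ly,y)\ge\lambda_0\|y\|^2-C(y,M\phi)^2-C(y,\phi')^2,\qquad y\in L^2 .
\end{equation}

Speeds always range over a fixed compact subset of $(2k,\infty)$, on which \eqref{coer} is uniform. The profile is a homoclinic orbit to a hyperbolic equilibrium and depends smoothly on $c$. Hence there is $\mu\in(0,\frac14]$ such that $\phi$ and all its derivatives in $(c,\xi)$ are $O(e^{-2\mu|\xi|})$. We call such functions \emph{localized}. This class is preserved by $G$, $K$, $J$ and $L$.

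Define
\[
\beta\triangleq-\frac{\phi'}{\phi(\phi+2\kappa)},\qquad g\triangleq h\beta,\qquad\cB(z)\triangleq-2(\beta z,LJz).
\]
If $v_t=JLv$, then $z=Lv$ solves $z_t=LJz$, and $\frac d{dt}\int\beta z^2=-\cB(z)$.

\begin{theorem}\label{positive}
For every $c>2k$, the form $\cB$ extends to a bounded nonnegative form on $L^2$, which vanishes only on the multiples of $M\phi$. More precisely, with $\zeta=Gz$,
\begin{equation}\label{squares}
\cB(z)=\int g'\Big(\zeta''-\frac{w''}{w}\zeta\Big)^2+\int W\Big(\zeta'-\frac{w'}{w}\zeta\Big)^2 ,
\end{equation}
where $W$ is a bounded function and
\begin{equation}\label{gW}
g'=\frac{b\,\phi\,(h-2\kappa)}{h(\phi+2\kappa)^2}>0,\qquad W\ge3g'\,\frac{(2h-\kappa)\phi+2\kappa h}{h(c+h)}>0 .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{profile}, $g^2=\Pi/(\phi+2\kappa)^2$. We differentiate this relation and use
\[
\Pi'=-2(h-\kappa)\phi',\qquad(h-\kappa)(\phi+2\kappa)+\Pi=b(h-2\kappa).
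\]
This gives the formula for $g'$. In particular $g'$ is localized, so $g$ and $\beta$ are bounded together with all their derivatives in $(c,\xi)$.

Put $f=4g-3b\beta$. Since $Jz=4\zeta'-\zeta'''$ and $KJz=\zeta'$, we have $\beta LJz=f\zeta'-g\zeta'''$. Multiplying by $-2z=-2(\zeta-\zeta'')$ and integrating by parts, we obtain
\begin{equation}\label{form}
\cB(z)=\int g'\zeta''^2+q\zeta'^2+(f'-g''')\zeta^2,\qquad q\triangleq3g'-f'=3b\beta'-g' .
\end{equation}
Thus $\cB$ is bounded on $L^2$.

By \eqref{profile}, $M\phi=\phi-3w=\phi(\phi+2\kappa)/(2b)$. Hence both $\beta M\phi=-\phi'/(2b)$ and $JM\phi=\phi'$ lie in $\ker L$, and
\[
(\beta z,LJM\phi)+(\beta M\phi,LJz)=0\qquad\text{for all }z\in H^1 .
\]
As $GM\phi=w$, the symmetric bilinear form in $\zeta$ associated with \eqref{form} vanishes whenever one argument is $w$. Write $\zeta=w\eta$ with $\eta\in C_c^\infty$, and subtract from \eqref{form} the value of the bilinear form at $(w,w\eta^2)$. The terms of order zero cancel, and
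\[
\zeta'^2-w'(w\eta^2)'=w^2\eta'^2,\qquad\zeta''^2-w''(w\eta^2)''=(w\eta''+2w'\eta')^2-2ww''\eta'^2 .
\]
This is \eqref{squares} with $W=q-2g'w''/w$. The quotients
\[
\frac{w'}w=\frac{2h\phi'}{\phi(c+h)},\qquad\frac{w''}{w}=4-\frac{6b}{c+h}
\]
are bounded, so \eqref{squares} extends by density to all $\zeta\in H^2$.

It remains to bound $W$ from below. Since $\Pi\le h(h-2\kappa)$,
\[
bgh'=\frac{b\phi\Pi}{h(\phi+2\kappa)}\le h(\phi+2\kappa)g',\qquad\text{whence}\qquad b\beta'=\frac{bg'}h-\frac{bgh'}{h^2}\ge\frac{h-\kappa}{h}\,g' .
\]
Consequently
\[
W=3b\beta'-9g'+\frac{12b}{c+h}g'\ge3g'\Big(\frac{2(\phi+2\kappa)}{c+h}-\frac\kappa h\Big).
\]
This is \eqref{gW}, because $c+h=2h+\phi$. Finally, $\cB(z)=0$ forces $(\zeta/w)'=0$, that is, $z\in\R M\phi$.
\end{proof}

We now add weights and nonlinear terms. Let $\omega>0$ satisfy $|\omega'|\le a\omega$ with $a\le\frac12$. Then
\begin{equation}\label{conj}
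\|\omega\mathsf Tf-\mathsf T(\omega f)\|\le Ca\|\omega f\|,\qquad\mathsf T\in\{\partial^iG,\ \partial^iK,\ M,\ L:\ i=0,1,2\}.
\end{equation}
Indeed, each $\mathsf T$ is a multiplication operator plus a convolution with a kernel that is $O(e^{-|x|})$, and $\int(e^{a|x|}-1)e^{-|x|}dx\le Ca$.

For a bounded smooth weight $\rho$ and $v,n\in H^1$, put $p=Kv$ and $\zeta=Gn$. Since $[K,\rho]=K(\rho'\partial+\partial\rho')K$, integration by parts gives
\begin{equation}\label{flux}
(\rho n,Jn)=-\frac12\int\rho'(n^2+3\zeta^2-3\zeta'^2),\qquad([K,\rho]v,Jn)=\int\rho'(p'\zeta'-p\zeta'').
\end{equation}
We shall also use
\begin{equation}\label{group}
-\frac18\le\frac{1-s^2}{(1+s^2)^2}\le1,\qquad s\in\R .
\end{equation}

Call $\rho$ \emph{$a$-admissible} if it is bounded together with all its derivatives, $0<\rho'\le a\rho$, and $|\rho''|\le a\rho'$. For a constant $A\ge1$ set
\[
E\triangleq\int\rho\big(\tfrac12vLv-\tfrac16v^3\big),\qquad I\triangleq\int\rho'\beta(Lv)^2,\qquad F_\rho(c,v)\triangleq E+AI .
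\]
If $u(t,\cdot+X(t))=\phi_{c(t)}+v(t)$, then \eqref{DP} becomes $v_t=\dot v$, where $\sigma=\dot X-c$, $\tau=\dot c$ and
\begin{equation}\label{vdot}
\dot v\triangleq J(Lv-\tfrac12v^2)+\sigma(\phi'+v')-\tau\partial_c\phi .
\end{equation}
In the next statement $\sigma$ and $\tau$ are arbitrary real numbers, and
\[
\dot F_\rho\triangleq(\partial_vF_\rho,\dot v)+\tau\partial_cF_\rho,\qquad\chi\triangleq\frac{LJ\phi'}{\|\phi'\|^2},\qquad r\triangleq|\sigma-(v,\chi)|+|\tau| .
\]

\begin{prop}\label{master}
Given $c^0>2k$, there are $A,C,\lambda,\delta_1>0$ with the following property. If $\rho$ is $a$-admissible, $v\in Y_c\cap H^1$, and $a+|c-c^0|+\|v\|_\infty<\delta_1$, then
\begin{gather}
\lambda\int\rho v^2\le F_\rho\le C\int\rho v^2,\label{Fcoer}\\
\dot F_\rho\le-\lambda\int\rho'v^2+Cr\Lambda,\qquad\Lambda\triangleq\int\rho v^2+\rho'(0)\|v\|_\infty .\label{Fdot}
\end{gather}
\end{prop}

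\begin{proof}
We take $\delta_1\le\mu$. Put $\omega=\sqrt{\rho'}$, $y=\omega v$, $p=Kv$ and $\epsilon=a+\|v\|_\infty$. Note that $\|y\|^2\le\Lambda$ and $|\sigma|\le r+C\epsilon$. The function $\rho_*\triangleq\rho-\rho(0)$ satisfies
\begin{equation}\label{rhostar}
|\rho_*(\xi)|\le|\xi|e^{a|\xi|}\min\{\rho'(0),\ \omega(0)\omega(\xi)\}.
\end{equation}
In Steps 1 and 2 the constants do not depend on $A$, $a$ or $\rho$.

\textbf{Step 1. The energy.} Let $n=Lv-\frac12v^2$ and $\zeta=Gn$. The gradient of $E$ is
\[
E_v=\tfrac12(\rho L+L\rho)v-\tfrac12\rho v^2=\rho n-\tfrac{3b}2[K,\rho]v .
\]
By \eqref{flux},
\[
(E_v,Jn)=-\frac12\int\rho'\big(n^2+3\zeta^2-3\zeta'^2+3b(p'\zeta'-p\zeta'')\big).
\]
By \eqref{conj}, the functions $\omega n$, $\omega\partial^i\zeta$, $\omega\partial^ip$ differ in $L^2$ by $O(\epsilon\|y\|)$ from $Ly$, $\partial^iGLy$, $\partial^iKy$. With $\mathsf T_0\triangleq-\partial^2GK$, it follows that
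\[
(E_v,Jn)=-\tfrac12\big((1+3G^2+3\partial^2G^2)Ly,Ly\big)-3b(\mathsf T_0y,Ly)+O(\epsilon\|y\|^2).
\]
The first multiplier is at least $\frac58$ by \eqref{group}. Both $\mathsf T_0$ and $L+\phi=c-3bK$ are nonnegative Fourier multipliers. Hence
\begin{equation}\label{E1}
(E_v,Jn)\le-\tfrac5{16}\|Ly\|^2+3b\|\phi\mathsf T_0y\|\,\|y\|+C\epsilon\|y\|^2 .
\end{equation}

Next, integration by parts and $L\phi'=0$ give
\[
(E_v,v')=-\int\rho'\big(\tfrac12vLv-\tfrac16v^3\big)+\frac12\int\rho\phi'v^2,\qquad(E_v,\phi')=\tfrac12(Lv,\rho_*\phi')-\frac12\int\rho\phi'v^2 .
\]
The last terms cancel in the sum. By \eqref{rhostar}, $(Lv,\rho_*\phi')$ is both $O(\omega(0)\|y\|)$ and $O(\rho'(0)\|v\|_\infty)$. Moreover $\omega(0)(v,\chi)=(y,\chi)+O(a\|y\|)$, since $\chi$ is localized. Splitting $\sigma=(v,\chi)+O(r)$, we obtain
\begin{equation}\label{E2}
\sigma(E_v,\phi'+v')\le C|(y,\chi)|\,\|y\|+C\epsilon\|y\|^2+Cr\Lambda .
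\end{equation}

Finally, $(v,L\partial_c\phi)=-(v,M\phi)=0$. We may therefore replace $\rho$ by $\rho_*$ in $((\rho L+L\rho)v,\partial_c\phi)$, and \eqref{rhostar} gives $(E_v,\partial_c\phi)=O(\Lambda)$. Also $\partial_cE=O(\int\rho v^2)$. Thus the terms of $\dot E$ containing $\tau$ are $O(r\Lambda)$.

\textbf{Step 2. The virial term.} Let $z=Lv$. Then
\[
\dot I=2(\rho'\beta z,L\dot v)+\tau\partial_cI,\qquad L\dot v=LJz-\tfrac12LJ(v^2)+\sigma(z'+\phi'v)+\tau M\phi .
\]
We have $LJ=h\partial+3(h-b)\partial G$. By \eqref{conj}, $\|\omega LJz-LJ(\omega z)\|\le Ca\|y\|$ and $\|\omega z-Ly\|\le Ca\|y\|$. Since $\cB$ is bounded,
\[
2(\rho'\beta z,LJz)=-\cB(Ly)+O(a\|y\|^2).
\]
The only part of $-(\rho'\beta z,LJ(v^2))$ with a derivative on $v$ is
\[
-\int\rho'g\,(hv-3bp)(v^2)'=\frac23\int(\rho'gh)'v^3-3b\int(\rho'gp)'v^2 .
\]
This part and the remaining one are $O(\|v\|_\infty\|y\|^2)$ by \eqref{conj}. The term with $\sigma$ equals
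\[
\sigma\int\big(2\rho'\beta\phi'zv-(\rho'\beta)'z^2\big)=O(|\sigma|\,\|y\|^2).
\]
The terms with $\tau$ are $O(r\Lambda)$. Altogether,
\begin{equation}\label{I1}
\dot I\le-\cB(Ly)+C\epsilon\|y\|^2+Cr\Lambda .
\end{equation}

\textbf{Step 3. The choice of $A$.} Put $\ell(y)\triangleq\|\phi\mathsf T_0y\|+|(y,\chi)|$. By \eqref{E1}--\eqref{I1},
\begin{gather*}
\dot F_\rho\le-\cQ_c(y)+CA(\epsilon\|y\|^2+r\Lambda),\\
\cQ_c(y)\triangleq\tfrac5{16}\|Ly\|^2-C_1\ell(y)\|y\|+A\cB(Ly),
\end{gather*}
where $C_1$ does not depend on $A$. We claim that $\cQ_{c^0}(y)\ge\frac14\lambda_0^2\|y\|^2$ on $Y_{c^0}$ for some $A$.

Suppose not. Since $\|Ly\|\ge\lambda_0\|y\|$ on $Y_{c^0}$, there are unit vectors $y_i\in Y_{c^0}$ with
\[
i\,\cB(Ly_i)+\tfrac1{16}\lambda_0^2\le C_1\ell(y_i).
\]
A subsequence converges weakly to some $y_\infty\in Y_{c^0}$, and $\cB(Ly_\infty)=0$ by lower semicontinuity. Theorem \ref{positive} gives $Ly_\infty\in\R M\phi$. Hence $(Ly_\infty,y_\infty)=0$, and $y_\infty=0$ by \eqref{coer}. The operator $\phi\mathsf T_0$ is compact, because $\phi$ and the symbol of $\mathsf T_0$ vanish at infinity. So $\ell(y_i)\to0$ along the subsequence, a contradiction.

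Fix this $A$. Since $v\in Y_c$ and $M\phi,\phi'$ are localized, $y=\omega v$ lies within $C(a+|c-c^0|)\|y\|$ of $Y_{c^0}$. The function $\cQ_c(y)$ is homogeneous of degree two in $y$, and Lipschitz in $(c,y)$ on bounded sets. This proves \eqref{Fdot} for small $\delta_1$.

Lastly, let $\tilde y=\sqrt\rho\,v$. Then $F_\rho=\frac12(L\tilde y,\tilde y)+O(A\epsilon\|\tilde y\|^2)$ by \eqref{conj}, while $(\tilde y,M\phi)$ and $(\tilde y,\phi')$ are $O(a\|\tilde y\|)$. So \eqref{Fcoer} follows from \eqref{coer}.
\end{proof}

\section{Asymptotic Stability of the DP Smooth Solitons}\label{s:4}

We treat $N\ge1$ solitons at once. For $C^1$ parameters $c_j(t)$ and $X_1(t)<\dots<X_N(t)$, put
\begin{gather*}
\phi_j\triangleq\phi_{c_j}(\cdot-X_j),\qquad R\triangleq\sum_j\phi_j,\qquad V\triangleq u-R,\qquad v_j\triangleq V(t,\cdot+X_j),\\
\sigma_j\triangleq\dot X_j-c_j,\qquad d\triangleq\min_j(X_{j+1}-X_j),\qquad\cN\triangleq\sum_j\int e^{-\mu|x-X_j|}V^2dx .
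\end{gather*}
When $N=1$ we set $d=D=\infty$, and all interaction terms below are absent. Equation \eqref{DP} becomes
\begin{equation}\label{Veq}
V_t=Jn+\Theta,\qquad n\triangleq-2kKV-RV-\tfrac12V^2,\qquad\Theta\triangleq\Gamma+\sum_j\Theta_j,
\end{equation}
where $\Theta_j\triangleq\sigma_j\phi_j'-\dot c_j\partial_c\phi_j$ and $\Gamma\triangleq-J\sum_{i<j}\phi_i\phi_j$. Note that $\|\Gamma\|\le Ce^{-\mu d}$. In the frame of the $j$th soliton,
\begin{equation}\label{vj}
\partial_tv_j=\dot v_j+\cE_j,\qquad\cE_j\triangleq\big(\Theta-\Theta_j-J((R-\phi_j)V)\big)(\cdot+X_j),
\end{equation}
where $\dot v_j$ is given by \eqref{vdot} with $(c,\sigma,\tau)=(c_j,\sigma_j,\dot c_j)$. We write $r_j$ for the corresponding value of $r$.

Suppose that $u(t)$ is $L^2$-close to a sum of well-separated solitons. As in \cite{MMT}, the implicit function theorem gives locally unique parameters such that
\begin{equation}\label{orth}
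v_j\in Y_{c_j},\qquad j=1,\dots,N .
\end{equation}
Indeed, up to a small error the Jacobian is diagonal, with entries $\|\phi_j'\|^2$ and $-(\partial_c\phi_j,M\phi_j)$. The correction to the parameters is bounded by a constant times the $L^2$ distance. The parameters are continuous in $t$, and they are $C^1$ for $t>0$ because $u\in C^1((0,\infty);H^{-1})$.

\begin{lemma}\label{modul}
If \eqref{orth} holds on a time interval and $\|V\|+d^{-1}$ is small, then
\[
|\sigma_j|\le C(\cN^{1/2}+e^{-\mu d}),\qquad|\dot c_j|\le r_j\le C(\cN+e^{-\mu d}).
\]
\end{lemma}

\begin{proof}
We differentiate \eqref{orth} using \eqref{vj}, parity, $JM\phi=\phi'$ and $L\phi'=0$. Dropping the index $j$, we get
\begin{align*}
\sigma\big(\|\phi'\|^2-(v,\phi'')\big)+\dot c\,(v,\partial_c\phi')&=(v,LJ\phi')-\tfrac12(v^2,J\phi')-(\cE,\phi'),\\
\dot c\,\big((\partial_c\phi,M\phi)-(v,M\partial_c\phi)\big)+\sigma(v,M\phi')&=\tfrac12(v^2,\phi')+(\cE,M\phi).
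\end{align*}
The pairings of $v$, $v^2$ and $\cE$ with a localized function are respectively $O(\cN^{1/2})$, $O(\cN)$ and $O\big(e^{-\mu d}(1+\sum_i(|\sigma_i|+|\dot c_i|))\big)$. This first bounds all $|\sigma_j|+|\dot c_j|$ by $C(\cN^{1/2}+e^{-\mu d})$. Substituting back gives the bound on $r_j$.
\end{proof}

For weights $\psi(t,x)$ and $\rho(t,x)$ define
\[
\cS_\psi\triangleq\frac12\int\psi VMV,\qquad\cH_\rho\triangleq-\int\rho\big(kVKV+\tfrac12RV^2+\tfrac16V^3\big).
\]
As functions of $(t,u)$ they have the form \eqref{class}. Their gradients are
\[
\cS_\psi'=\tfrac12(\psi M+M\psi)V=M(\psi V)+\tfrac32[K,\psi]V,\qquad\cH_\rho'=\rho n-k[K,\rho]V .
\]
With $p=KV$ and $\zeta=Gn$, equations \eqref{Veq} and \eqref{flux} give, for arbitrary parameters,
\begin{align}
\dot\cS_\psi&=\cS_{\psi_t}+\int\psi_xf_S(R,V)-\frac12\int\psi R_xV^2+(\cS_\psi',\Theta),\label{Sdot}\\
\dot\cH_\rho&=\cH_{\rho_t}+\int\rho_xf_H(R,V)-\frac12\int\rho R_tV^2+(\cH_\rho',\Theta),\label{Hdot}
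\end{align}
where
\begin{align*}
f_S(R,V)&\triangleq k(4p^2-p_x^2)+\tfrac12RV^2+\tfrac13V^3+\tfrac32(p_x\zeta_x-p\zeta_{xx}),\\
f_H(R,V)&\triangleq-\tfrac12(n^2+3\zeta^2-3\zeta_x^2)-k(p_x\zeta_x-p\zeta_{xx}).
\end{align*}
We compute all formal derivatives for $V\in H^1$, at a fixed time and with the parameters and their derivatives frozen. The resulting identities and inequalities extend by continuity to $V\in L^2\cap L^\infty$. To see this, mollify $V$ and restore \eqref{orth} by a finite-rank correction, which tends to zero in $L^2\cap L^\infty$.

Away from the solitons the flux has a sign.

\begin{lemma}\label{free}
For each $\theta>0$ there is $a_\theta>0$ with the following property. Let $\psi$ be bounded and smooth with $|\psi''|\le a_\theta|\psi'|$, and let $\|V\|_\infty\le a_\theta$. Assume either that $\psi'>0$ and $\gamma\ge2k+\theta$, or that $\psi'<0$ and $\gamma\le-\frac k4-\theta$. Then
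\[
\int\psi'\big(f_S(0,V)-\tfrac\gamma2VMV\big)\le0 .
\]
\end{lemma}

\begin{proof}
Let $y=|\psi'|^{1/2}V$. By \eqref{conj}, Plancherel's theorem and the identity
\[
4-s^2-\frac{6s^2}{1+s^2}=\frac{(4+s^2)(1-s^2)}{1+s^2},
\]
the integral equals
\[
\frac{\operatorname{sgn}\psi'}2\int\frac{1+s^2}{4+s^2}\Big(\frac{2k(1-s^2)}{(1+s^2)^2}-\gamma\Big)|\hat y(s)|^2ds+O\big(a_\theta(1+|\gamma|)\|y\|^2\big).
\]
By \eqref{group}, the main term is at most $-\lambda_\theta(1+|\gamma|)\|y\|^2$ for some $\lambda_\theta>0$.
\end{proof}

We now build the Lyapunov functional. Let
\begin{gather*}
\Psi(x)\triangleq(1+e^{-ax})^{-1},\qquad\Psi_j\triangleq\Psi(\cdot-X_j),\\
Z_j\triangleq\tfrac12(X_j+X_{j+1}),\qquad\gamma_j\triangleq(j+1)(c_{j+1}-c_j),\\
\rho\triangleq1+\sum_{j\le N}\Psi_j,\qquad\tilde\rho\triangleq c_1+\sum_{j\le N}c_j\Psi_j+\sum_{j<N}\gamma_j\Psi(\cdot-Z_j).
\end{gather*}
Let $A_j$ be the constant $A$ of Proposition \ref{master} for the speed $c_j^0$. Let $h_j,\beta_j,L_j$ be the objects of Section \ref{s:3} associated with $\phi_j$. Set
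\[
\cF\triangleq\cH_\rho+\cS_{\tilde\rho}+\sum_jA_j\int\Psi_j'\beta_j(L_jV)^2 .
\]
The weights $j+\Psi$ are $a$-admissible. For $N=1$ we simply have $\cF=F_{1+\Psi}(c_1,v_1)$.

\begin{lemma}\label{lyap}
Choose $a$ small, then $\delta$ small, and then $D$ large. Suppose that \eqref{orth} holds on $[1,T]$, together with
\begin{equation}\label{boot}
\|V\|+\sum_j|c_j-c_j^0|\le\delta,\qquad d\ge D/2 .
\end{equation}
Then, with $C$ independent of $\delta$, $D$ and $T$,
\[
\|V(t)\|^2+\int_1^t\cN\le C\|V(1)\|^2+C\int_1^te^{-ad/2},\qquad1\le t\le T .
\]
\end{lemma}

\begin{proof}
The data under consideration are bounded in $L^2$. So \eqref{apriori} and \eqref{interp} give
\begin{equation}\label{Vinf}
V_x\le C,\qquad\|V\|_\infty\le C\|V\|^{2/3}\qquad(t\ge1).
\end{equation}
Let $\rho_j\triangleq j+\Psi_j$. Since $c_1+\sum_{i<j}(c_i+\gamma_i)=jc_j$, we have
\begin{equation}\label{near}
|\rho-\rho_j|+|\tilde\rho-c_j\rho_j|\le Ce^{-ad/2}e^{a|x-X_j|}.
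\end{equation}
The function $\tilde c\triangleq\tilde\rho/\rho$ satisfies $\tilde c\ge c_1$ and $|\tilde c_x|\le a\tilde c$. Write $o(1)$ for quantities which tend to zero as $D\to\infty$ with $a$ fixed. Where $|x-X_j|\le d/4$, we have $\tilde c=c_j+o(1)$ and $R=\phi_j+o(1)$. Outside these $N$ intervals, $R=o(1)$. In particular $\tilde c-R\ge2k-o(1)$ everywhere.

\textbf{Step 1. Shocks.} When $\cF$ is written in the form \eqref{class}, we have $\alpha_3=\rho$ and $\alpha_2=\tilde\rho+2\sum_jA_j\Psi_j'\beta_jh_j^2$. Therefore
\[
\alpha_2-\alpha_3u\ge\rho\big(\tilde c-R-\|V\|_\infty-Ca\big)>0,
\]
and Lemma \ref{chain} applies to $\cF$.

\textbf{Step 2. Coercivity.} We claim that $\cF$ is comparable to $\|V\|^2$. For $N=1$ this is \eqref{Fcoer}. In general, let $y=\sqrt\rho\,V$. By \eqref{conj},
\[
2\cF=\mathfrak q(y)+O\big((a+\|V\|_\infty)\|y\|^2\big),\qquad\mathfrak q(y)\triangleq(\tilde cy,My)-2k(y,Ky)-(Ry,y).
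\]
Take a partition $\sum_{j=0}^N\vartheta_j^2=1$ with $|\vartheta_j'|\le C/d$. For $j\ge1$ we require $\vartheta_j=1$ on $|x-X_j|\le d/8$ and $\vartheta_j=0$ on $|x-X_j|\ge d/4$. Put $y_j=\vartheta_jy$. Since $\|[K,\vartheta_j]\|\le C/d$,
\[
\mathfrak q(y)=\mathfrak q(y_0)+\sum_{j\ge1}(L_jy_j,y_j)+o(1)\|y\|^2 .
\]
By \eqref{orth} and \eqref{coer}, $(L_jy_j,y_j)\ge\lambda_0\|y_j\|^2-(Ca+o(1))\|y\|^2$. On the support of $y_0$ we have $R=o(1)$. Using $M\ge\frac14$, $K\le\frac14$ and \eqref{conj} with $\omega=\sqrt{\tilde c}$, we get
\[
\mathfrak q(y_0)\ge\big(\tfrac14(c_1-2k)-Ca-o(1)\big)\|y_0\|^2 .
\]
The claim follows.

\textbf{Step 3. The formal derivative.} Let $\dot F_j$ be the quantity $\dot F_{j+\Psi}$ of Proposition \ref{master}, evaluated at $(c_j,v_j,\sigma_j,\dot c_j)$. We claim that
\begin{equation}\label{split}
\begin{aligned}
\dot\cF={}&\sum_j\dot F_j+\sum_{j<N}\gamma_j\int\Psi'(x-Z_j)\big(f_S(0,V)-\tfrac12\dot Z_jVMV\big)\\
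&+O\Big(\|V\|^2\sum_j|\dot c_j|+e^{-ad/2}\Big).
\end{aligned}
\end{equation}
The energy part of $\dot F_j$ is the sum of \eqref{Sdot} and \eqref{Hdot} with $(R,\Theta,\rho,\psi)$ replaced by $(\phi_j,\Theta_j,\rho_j,c_j\rho_j)$. We compare the two sides of \eqref{split} term by term, recalling that $V$, $\sigma_j$ and $\dot c_j$ are bounded and that $a\le\mu$.
\begin{itemize}
\item The terms in which $\partial_t$ falls on a coefficient $c_j$ or $\gamma_j$ of a weight are $O(\|V\|^2\sum|\dot c_j|)$.
\item Every other term with a differentiated weight contains $\Psi_j'$ or $\Psi'(\cdot-Z_j)$. Deleting $\phi_i$ from $R$ changes the densities and fluxes pointwise by $O(e^{-2\mu|x-X_i|})$. At a cost $O(e^{-ad/2})$, we may thus replace $R$ by $\phi_j$ in the first case and by $0$ in the second.
\item The terms with $\Gamma$ are $O(e^{-\mu d})$. Each remaining term of \eqref{Sdot} and \eqref{Hdot} is linear in one of $\partial_x\phi_j$, $\partial_t\phi_j$, $\Theta_j$. It is the integral of a weight against a function which is $O(e^{-2\mu|x-X_j|})$. By \eqref{near}, replacing $(R,\rho,\tilde\rho)$ by $(\phi_j,\rho_j,c_j\rho_j)$ in it costs $O(e^{-ad/2})$.
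\item By \eqref{vj}, the formal derivative of the $j$th virial term differs from its counterpart in $\dot F_j$ by $2A_j(\Psi'\beta Lv_j,L\cE_j)$, with $c=c_j$. The derivative of $V$ in $\cE_j$ is removed by one integration by parts, as in Step 2 of Proposition \ref{master}. The result is $O(e^{-ad})$.
\end{itemize}
This proves \eqref{split}.

By Lemma \ref{modul}, $\dot Z_j\ge c_1^0$. So the second sum in \eqref{split} is nonpositive, by Lemma \ref{free} with $\theta=c_1^0-2k$. We bound the first sum by \eqref{Fdot}, Lemma \ref{modul} and \eqref{Vinf}. Since $\Psi'\ge\frac a4e^{-\mu|x|}$, we obtain
\[
\dot\cF\le-\Big(\frac{\lambda a}4-C\delta^{2/3}\Big)\cN+Ce^{-ad/2}\le-\frac{\lambda a}8\cN+Ce^{-ad/2}.
\]
Together with Steps 1 and 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trains}]
Fix $a$ and $\delta$ as in Lemma \ref{lyap}, and take the exponent $\lambda$ in the definition of $\e$ to be $a/4$.

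\textbf{Step 1. Short times.} On $[0,1]$, first use the parameters $c_j=c_j^0$ and $X_j=X_j^0+c_j^0t$. Then $\Theta=\Gamma$, and \eqref{Sdot} with $\psi=1$ gives $\dot\cS_1\le C\cS_1+Ce^{-2\mu D}$. No $L^\infty$ norm enters this estimate. We apply Lemma \ref{chain} on $[s,t]$ and let $s\to0$. Gronwall's inequality then gives $\|V\|\le C\e$ on $[0,1]$. After adjusting the parameters to satisfy \eqref{orth}, we have $\|V\|+\sum|c_j-c_j^0|\le C\e$ and $d\ge D-1$ on $[0,1]$.

\textbf{Step 2. Orbital stability.} As long as \eqref{boot} holds, Lemma \ref{modul} bounds $\dot X_{j+1}-\dot X_j$ from below by a constant $\gamma_0>0$. Hence $d(t)\ge D-1+\gamma_0(t-1)$ and $\int_1^te^{-ad/2}\le C\e^2$. Lemmas \ref{lyap} and \ref{modul} yield
\begin{equation}\label{global}
\|V(t)\|^2+\int_1^t\Big(\cN+e^{-\mu d}+\sum_j|\dot c_j|\Big)\le C\e^2 .
\end{equation}
For small $\e_0$ this strictly improves \eqref{boot}. By continuity, the decomposition and \eqref{global} hold for all $t\ge1$. With \eqref{Vinf}, this gives the $L^2$ and $L^\infty$ bounds. It also shows that $c_j(t)$ has a limit $c_j^+=c_j^0+O(\e)$.

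\textbf{Step 3. Convergence.} Let $a'\le a_{\theta/2}$ be small, and reduce $\e_0$ so that $\|V\|_\infty\le a_{\theta/2}$ for $t\ge1$. For $x_0>0$ let
\[
\psi(t,x)\triangleq\big(1+e^{-a'(\pm(x-\gamma t)-x_0)}\big)^{-1},
\]
where $\gamma=2k+\frac\theta2$ for the upper sign and $\gamma=-\frac k4-\frac\theta2$ for the lower sign. By \eqref{conj}, $\cS_\psi$ is comparable to $\int\psi V^2$. The difference $f_S(R,V)-f_S(0,V)$ consists of $\frac12RV^2$ and of products of $p$ or $p_x$ with $\partial^iG(\phi_jV)$, $i=1,2$. By \eqref{conj} with the weights $\cosh(\mu(x-X_j))^{\pm1/2}$, its $L^1$ norm is $O(\cN)$. Also $|(\cS_\psi',\Theta_j)|\le C\cN^{1/2}(|\sigma_j|+|\dot c_j|)$. Hence \eqref{Sdot} and Lemmas \ref{modul} and \ref{free} give
\[
\dot\cS_\psi\le C(\cN+e^{-\mu d}),
\]
uniformly in $x_0$.

For large $t$, one of the two weights is at least $\frac12$ at each point within distance $1$ of $\Omega_\theta(t)$. By Lemma \ref{chain}, for every $t_0\ge1$,
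\[
\limsup_{t\to\infty}\int_{\operatorname{dist}(x,\Omega_\theta(t))\le1}V^2\le C\sum_\pm\int\psi(t_0)V(t_0)^2+C\int_{t_0}^\infty(\cN+e^{-\mu d}).
\]
Let $x_0\to\infty$ and then $t_0\to\infty$. By \eqref{global}, the left side is zero. The first inequality in \eqref{interp} then gives $V\to0$ in $L^\infty(\Omega_\theta(t))$. Since $c_j(t)\to c_j^+$, the stated convergence follows.

Finally, $X_j(t)-(2k+\theta)t\to\infty$ if $\e_0$ is small. Hence $\cN(t)\to0$, and Lemma \ref{modul} gives $\dot X_j\to c_j^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
Statements (1) and (2) are the case $N=1$ of the preceding proof. For (3) we drop the index $j$, take $\alpha_*=a/2$, and use the $a$-admissible weights
\[
\rho(\xi)=\frac{e^{2\alpha\xi}}{1+e^{2\alpha(\xi-l)}},\qquad l>0 .
\]
As $l\to\infty$, $\rho$ and $\rho'$ increase to $e^{2\alpha\xi}$ and $2\alpha e^{2\alpha\xi}$.

By \eqref{conj}, the formal derivative of $\frac12\int\rho(x)u^2$ satisfies
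\[
\int\big(\tfrac13\rho'u^3-\rho uP_x\big)\le C(1+\|u\|_\infty)\int\rho u^2 .
\]
Since $\|u\|_\infty\in L^1(0,1)$, Lemma \ref{chain} and Gronwall's inequality give $e^{\alpha x}u(1)\in L^2$. Thus $\cW(t)\triangleq\int e^{2\alpha\xi}v(t)^2d\xi$ is finite at $t=1$.

For $t\ge1$, Lemma \ref{chain} applies to $F_\rho(c,v)$, because $\alpha_2-\alpha_3u\ge\rho\,(h-\|v\|_\infty-Ca)>0$. We have $r\le C\cN$ by Lemma \ref{modul}, and $\rho'(0)\cN\le\int\rho'v^2$. For small $\e_0$, Proposition \ref{master} therefore gives
\[
\dot F_\rho\le-\frac\lambda2\int\rho'v^2+C\cN F_\rho .
\]
We apply Gronwall's inequality, using \eqref{global} and \eqref{Fcoer}, and let $l\to\infty$. This yields
\[
\cW(t_2)+\alpha\int_{t_1}^{t_2}\cW\le C_2\cW(t_1),\qquad1\le t_1\le t_2,
\]
with $C_2$ independent of $\alpha$. Hence
\[
\alpha T\,\cW(t+T)\le C_2\alpha\int_t^{t+T}\cW\le C_2^2\,\cW(t).
\]
The choice $T=2C_2^2/\alpha$ shows that $\cW(t)=O(e^{-2\lambda\alpha t})$, for a new $\lambda>0$ independent of $\alpha$.

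Since $\cN\le\cW$, Lemma \ref{modul} gives $|\dot c|+|\dot X-c|=O(e^{-\lambda\alpha t})$. So there is $X^+$ such that
\[
|c(t)-c^+|+|X(t)-c^+t-X^+|=O(e^{-\lambda\alpha t}).
\]
As $\phi'$ and $\partial_c\phi$ are localized and $\alpha<2\mu$, statement (3) follows.
\end{proof}

\end{document}
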